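\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\def\bigO{{\cal O}}
\def\Res{{\rm Res}}
\newcommand{\e}{\epsilon}
\newcommand{\lb}{\lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumptions}[theorem]{Assumptions}

\begin{document}
\title{The KdV hierarchy: universality at all times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the small dispersion limit of the KdV hierarchy for bounded analytic initial data of arbitrary shape, including periodic data and data with many humps. For generic data we classify the critical points in the whole $(x,t)$-plane: they are soliton edges, harmonic edges, crossings of two such edges, and gradient catastrophes. We obtain the asymptotics of the solution near each of them, with any number of oscillatory phases in the background. In particular, the Painlev\'e transcendent which describes the first breaking in Dubrovin's universality conjecture also describes all later breakings. Inside an oscillatory zone it gives the local mean at order $\e^{2/7}$, and its primitive corrects the oscillations at order $\e^{1/7}$. The proofs use no scattering data.
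\end{abstract}

\section{Introduction}

The subject of this paper is the critical behavior of the KdV hierarchy as $\e\to0$, at times when dispersive shocks \cite{GP} have already formed. The $m$-th equation of the hierarchy is the compatibility condition
\begin{equation}\label{KdVm}
u_t=\tfrac12\e^2B_{xxx}+2(u-\lb)B_x+u_xB
\end{equation}
of the Lax system
\begin{equation}\label{Lax}
\e^2\psi_{xx}+u\psi=\lb\psi,\qquad \psi_t=B\psi_x-\tfrac12B_x\psi .
\end{equation}
Here $B=(-4\lb)^m+\dots$ is the polynomial in $\lb$ recalled in (\ref{B}). For $m=1$ we have $B=-4\lb-2u$, and (\ref{KdVm}) is the KdV equation $u_t+6uu_x+\e^2u_{xxx}=0$. Setting $\e=0$ gives
\begin{equation}\label{Hopf}
u_t+C_mu^mu_x=0,\qquad C_m=(-1)^{m+1}\frac{2^m(2m+1)!!}{m!}.
\end{equation}

Solutions of (\ref{Hopf}) break in finite time. Dubrovin \cite{D} conjectured that near a generic breaking point $(x_*,t_*)$, any Hamiltonian perturbation of such an equation has the behavior
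\begin{equation}\label{XT}
u\approx u_*+a_1\e^{2/7}U(X,T),\qquad X=a_2\frac{x-x_*-a_3(t-t_*)}{\e^{6/7}},\quad T=a_4\frac{t-t_*}{\e^{4/7}}.
\end{equation}
For KdV this was proposed earlier by Suleimanov \cite{Su}. The function $U$ is the real pole-free solution, constructed in \cite{CV1}, of the ${\rm P_I^2}$ equation
\[
X=TU-\Big[\frac16U^3+\frac1{24}(U_X^2+2UU_{XX})+\frac1{240}U_{XXXX}\Big]
\]
with $U\sim\mp(6|X|)^{1/3}$ as $X\to\pm\infty$. Claeys and Grava proved (\ref{XT}) for KdV \cite{CG1} and for the hierarchy \cite{CG4}, at the first breaking of analytic data with one negative hump.

After breaking, the weak limit of the KdV solution is governed by the variational problem of Lax and Levermore \cite{LL}, which Venakides \cite{V1} carried over to periodic data. The oscillations are $g$-phase waves modulated by the Whitham equations \cite{FFM,V2}. For one hump and away from phase transitions, this was proved by Deift, Venakides and Zhou \cite{DVZ}. Claeys and Grava found two further critical regimes on the boundary between $g=0$ and $g=1$: a Painlev\'e II regime at the harmonic edge \cite{CG2} and a train of solitons at the other edge \cite{CG3}. The resulting picture is surveyed in \cite{CG5}.

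This is only the first stage of the evolution. The Whitham equations break in their turn, new phases appear, and oscillatory zones collide \cite{G,GT}. Does the same transcendent govern the later catastrophes? Are there generic critical regimes besides the three known ones? We show that the answers are yes and no, respectively, for every flow of the hierarchy, at all times, and for data of any shape.

\subsection{Statement of results}

\begin{assumptions}\label{ass}\
\begin{itemize}
\item[(a)] $u_0:\R\to\R$ is real analytic, and it is bounded together with each derivative.
\item[(b)] All critical points of $u_0$ are non-degenerate.
\end{itemize}
\end{assumptions}

By $u(x,t,\e)$ we mean a smooth solution of (\ref{KdVm}) with $u(x,0,\e)=u_0(x)$ which, for each fixed $\e$, is bounded together with each derivative on every strip $|t|\le t_0$. As in \cite{CG4}, we take its existence as given.

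The critical points are defined by a scalar function which plays the role of the $G$-function in \cite{DVZ,CG4}. It is useful to define it for several times $\mathbf t=(t_1,\dots,t_L)$ at once. Equation (\ref{KdVm}) corresponds to $t_m=t$ and $t_j=0$ for $j\ne m$. With the principal square root, let
\[
p(y,\lb)=\sqrt{\lb-u_0(y)},\qquad S_0(y,\lb)=\int_0^yp(y',\lb)\,dy'.
\]

\begin{definition}\label{defS}
A \emph{phase} at $(x,\mathbf t)$ is an analytic function $S$ on $\C\setminus\R$ with $S(\bar\lb)=\overline{S(\lb)}$, whose derivative is locally of Hardy class $H^2$ up to $\R$, and which has the following properties.
\begin{itemize}
\item[(a)] $S(\lb)=S_0(x,\lb)+\sum_j(-4)^jt_j\lb^{j+1/2}+\bigO(\lb^{-1/2})$ as $\lb\to\infty$.
\item[(b)] For almost every $\xi\in\R$ there is a real number $y=y(\xi)$, the \emph{label}, such that
\[
\Re\big(S(\lb)-S_0(y,\lb)\big)=0,\qquad \Im\big(S'(\lb)-\partial_\lb S_0(y,\lb)\big)=0\qquad\mbox{at }\lb=\xi+i0.
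\]
\end{itemize}
\end{definition}

We prove in Section \ref{secS} that the phase exists and is unique, and that its label is continuous. The equation $\lb=u_0(y(\lb))$ has finitely many real roots, which we call \emph{contacts}. Before breaking there is one contact, the value of the solution of (\ref{Hopf}). In general, the closure of $\{\xi:\xi<u_0(y(\xi))\}$ is a union of bands
\[
\Sigma=(-\infty,\beta_0]\cup[\beta_1,\beta_2]\cup\dots\cup[\beta_{2g-1},\beta_{2g}].
\]

Let $\lb_*$ be a contact and $y_*=y(\lb_*)$. If $u_0'(y_*)\neq0$ we speak of a \emph{turning} contact. In that case let $f$ be the local inverse of $u_0$ at $y_*$. The square of $\frac{d}{d\lb}\big(S(\lb)-S_0(f(\lb),\lb)\big)$ is analytic at $\lb_*$, and the order $n$ of its zero is the \emph{order} of the contact. If $u_0'(y_*)=0$ the contact is \emph{extremal}, and we put $n=1$. The possibilities are as follows.
\begin{center}
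\begin{tabular}{llll}
position & order & defect & simplest singular case\\ \hline
endpoint of $\Sigma$ & $4j+1$ & $2j$ & $n=5$: gradient catastrophe\\
interior of $\Sigma$ & $4j$ & $2j-1$ & $n=4$: harmonic edge\\
outside $\Sigma$ & $4j-2$ & $2j-1$ & $n=2$: soliton edge
\end{tabular}
\end{center}
A contact is \emph{singular} if $n>1$. The \emph{defect} of $(x,t)$ is the sum of the defects of its contacts, and $(x,t)$ is \emph{regular} if its defect is zero.

Our first result says that an arbitrarily small change of any datum removes all higher singularities from the whole plane. For small $\tau\in\R^2$, define $u_0^\tau$ by
\[
u_0^\tau\big(y+6\tau_1u_0(y)-30\tau_2u_0(y)^2\big)=u_0(y).
\]
This preserves Assumptions \ref{ass}, as well as periodicity or rapid decay.

\begin{theorem}\label{th1}
Let $u_0$ satisfy Assumptions \ref{ass} and let $m\ge1$. For almost every small $\tau$, the datum $u_0^\tau$ has defect at most $2$ at every point $(x,t)\in\R^2$. Thus every point is regular, a harmonic edge, a soliton edge, a crossing of two such edges, or a gradient catastrophe.

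For the datum $u_0$ itself, all but countably many $x$ are regular at each time. If $m=1$, the points of defect at least $2$ form a countable subset of $\R^2$.
\end{theorem}

To state the asymptotics, fix a point $(x_*,t_*)$, with phase $S$ and bands $\Sigma$. Write $\delta x=x-x_*$, $\delta t=t-t_*$ and $\delta=|\delta x|+|\delta t|$. Let $\mathcal R=\prod_j(\lb-\beta_j)$, and let $\Omega_j$ be the Abelian integrals with
\[
\Omega_j'=\frac{P_j}{\sqrt{\mathcal R}},\qquad \Omega_j=(-4)^j\lb^{j+1/2}+\bigO(\lb^{-1/2}),\qquad \Re\Omega_j=0\mbox{ on }\Sigma,
\]
where $P_j$ is a polynomial of degree $g+j$. Define $\bar u$ by $\Omega_0=\lb^{1/2}-\frac12\bar u\lb^{-1/2}+\dots$, and put
\begin{equation}\label{z}
\mathcal S=S+\delta x\,\Omega_0+\delta t\,\Omega_m,\qquad z_j=\frac1{\pi\e}\Im\big(\mathcal S(\xi+i0)-S_0(y(\xi),\xi+i0)\big),
\end{equation}
with $\xi$ in the $j$-th gap $(\beta_{2j-2},\beta_{2j-1})$. By Definition \ref{defS}(b), $z_j$ does not depend on $\xi$. The vector $z\in\R^g$ is affine in $(x,t)$, and $\nu=\e\partial_xz$ is constant. Let
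\begin{equation}\label{IM}
W(z)=\bar u+2\e^2\partial_x^2\ln\vartheta(z)
\end{equation}
be the finite-gap potential with spectrum $\Sigma$. Here $\vartheta>0$ is a Riemann theta function on the real torus, whose origin is fixed in Section \ref{secM}. Let $e_j(z)$ be the square of the eigenfunction of $\e^2\partial_x^2+W$ at $\beta_j$, normalized to have mean $1$. Finally, the motion of the non-singular endpoints contributes a term
\begin{equation}\label{Cterm}
\mathcal C=\sum_jq_j(\delta x,\delta t)\,\partial_xe_j(z)=\bigO(\delta^2/\e),
\end{equation}
where the $q_j$ are quadratic forms, independent of $\e$, given in (\ref{qj}).

In the next two theorems we assume $u_0'(y_*)<0$ at the singular contact. The opposite case follows by considering $u(-x,-t,\e)$. We write $Q$ for the primitive of $U$ in $X$ which appears in (\ref{YI}).

\begin{theorem}\label{th2}
Let $u_0$ satisfy Assumptions \ref{ass}. Suppose that the only singular contact at $(x_*,t_*)$ is an endpoint $\beta_i$ of order $5$. Define $X,T$ by (\ref{XT}), with the constants (\ref{a234}). Let $\e\to0$ with $X$ and $\e^{-4/7}\delta t$ bounded. Then
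\begin{equation}\label{strong}
u(x,t,\e)=W(z)+\mathcal C+2a_2\,\e^{1/7}Q(X,T)\;\e\partial_xe_i(z)+\bigO(\e^{2/7}).
\end{equation}
Moreover, for each fixed value of $\e^{-4/7}\delta t$,
\begin{equation}\label{weak}
\e^{-2/7}\big(u(x,t,\e)-\bar u\big)\longrightarrow 2a_2^2\,U(X,T)
\end{equation}
in the sense of distributions in $X$.
\end{theorem}

So Dubrovin's formula holds for the local mean at every such catastrophe, whatever the number of phases. For $g\geq1$ the function $e_i$ is not constant, and the pointwise effect of the catastrophe has the larger order $\e^{1/7}$. Example \ref{ex} shows that every $g$ occurs.

\begin{theorem}\label{th3}
Let $u_0$ satisfy Assumptions \ref{ass} and let $\e\to0$.
\begin{itemize}
\item[(a)] If $(x_*,t_*)$ is regular and $\delta=\bigO(\e)$, then $u=W(z)+\bigO(\e)$.
\item[(b)] If the only singular contact $\lb_*$ has order $4$ and $\delta=\bigO(\e^{2/3})$, then
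\[
u=W(z)+\mathcal C+\frac{2\e^{1/3}}{\gamma}\Big(q(s)\,\e\partial_x\Im\psi^2-\mathcal D(s)\,\e\partial_x|\psi|^2\Big)+\bigO(\e^{2/3}).
\]
Here $q$ is the Hastings--McLeod solution of $q''=sq+2q^3$, and $\mathcal D(s)=\int_s^\infty q^2$. The constant $\gamma>0$, the variable $s$, and the Bloch function $\psi$ of $W$ at $\lb_*$ are given in (\ref{harmdata}).
\item[(c)] If the only singular contact $\lb_*$ has order $2$ and $\delta=\bigO(\e|\ln\e|)$, then
\[
u=W(z+k\mathbf h)+2\e^2\partial_x^2\ln\Big(1+c_k\,\e^{k+1/2}e^{-\ell/\e}\,\mathcal I(z+k\mathbf h)\Big)+\bigO(\e^{1/2}\ln^2\e).
\]
Here $\ell=2\Re(\delta x\,\Omega_0+\delta t\,\Omega_m)(\lb_*)$, and $k=\max\{0,\lfloor\ell/(\e\ln\e)\rfloor\}$ is held fixed in the differentiation. The vector $\mathbf h$, the constants $c_k>0$ and the function $\mathcal I>0$ are given in Section \ref{secsol}.
\item[(d)] At a crossing of two harmonic edges, (b) holds with one Painlev\'e term for each contact. At any other crossing, and for $\delta=\bigO(\e|\ln\e|)$, $u$ equals up to $\bigO(\e^{1/3})$ the potential (\ref{Wsharp}), which is a translate of $W$ carrying one soliton for each contact of order $2$.
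\end{itemize}
\end{theorem}

\begin{remark}
For $g=0$ and $m=1$, parts (b) and (c) reduce to the leading terms in \cite{CG2,CG3}. For $g=0$ and one hump, \cite{CG4} gives a pointwise version of (\ref{weak}) with a further correction. Our results concern the integrable hierarchy only. We do not treat non-integrable perturbations, nor the matching of the different scaling windows asked for in \cite{CG5}.
\end{remark}

The proofs rest on the following idea. We extend the label to complex $\lb$ by solving $\Re(S(\lb)-S_0(y,\lb))=0$. The transfer matrix of (\ref{Lax}) from $(y(\lb),0)$ to $(x,t)$ is then not exponentially large, so it can be approximated using the data near $y(\lb)$ alone. Because $y(\lb)$ is not analytic, the approximation is not analytic either, but its $\bar\partial$-derivative is $\bigO(\e)$. No reflection coefficient, eigenvalue or tunneling estimate is needed, and this is why the shape of $u_0$ plays no role.

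Several tools are borrowed. The use of $\bar\partial$-problems in steepest descent arguments is due to McLaughlin and Miller \cite{MM}, and KdV flows have been constructed without scattering data by Kotani \cite{Ko}. The local models, and the way they are fitted to the phase, come from random matrix theory \cite{DKMVZ,BI,CK,CV2,BL,C,Mo}. The table of contacts parallels the classification of equilibrium measures in \cite{DKM,DKMVZ}, and Theorem \ref{th1} is a relative of the generic regularity theorem of Kuijlaars and McLaughlin \cite{KM}.

\section{The phase function for the KdV hierarchy}\label{secS}

We write $\lb=\xi+i\eta$ and fix $a<\inf u_0$, $b>\sup u_0$. For real $c$, let $w_c=\Re(S-S_0(c,\cdot))$ and $h_c(\xi)=\partial_\eta w_c(\xi+i0)$. The function $w_c$ is continuous on $\C$, and its Laplacian is the measure $2h_c\,d\xi$ on $\R$. Definition \ref{defS}(b) says that
\begin{equation}\label{stair}
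w_c(\xi)=\int_c^{y(\xi)}\sqrt{(\xi-u_0)_+}\,dy,\qquad h_c(\xi)=\int_c^{y(\xi)}\frac{\mathbf 1_{u_0>\xi}}{2\sqrt{u_0-\xi}}\,dy .
\end{equation}
As the upper limit increases, the pair of right-hand sides traces an increasing staircase, injectively. It moves horizontally across the \emph{barriers} $u_0<\xi$ and vertically across the \emph{wells} $u_0>\xi$. If the limits are bounded, the second integral has at most logarithmic singularities in $\xi$, by Assumption \ref{ass}(b).

We will often use the identity
\begin{equation}\label{ratio}
\frac{\Re(\sqrt\lb\,v)}{\Re\sqrt\lb}=\Re v-(|\lb|-\xi)\frac{\Im v}{\eta}.
\end{equation}
Its right-hand side is smooth for $\lb\neq0$ if $v$ is smooth and $v(\bar\lb)=\overline{v(\lb)}$. In particular, $\Re p=(1+\bigO(\lb^{-1}))\Re\sqrt\lb$ for large $\lb$.

\subsection{Existence and uniqueness}

\begin{lemma}\label{lemex}
At each point $\mathbf p=(x,\mathbf t)$ there is a unique phase, and its label is locally bounded. The phases at two points satisfy $\|S_1'-S_2'\|\le C|\mathbf p_1-\mathbf p_2|$ in $L^2$ of any fixed compact subset of $\C$.
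\end{lemma}

\begin{proof}
Let $G=S_1-S_2$ be a difference of two phases. Then $\Re G=0$ to the left of $a$ and $\Im G'=0$ to the right of $b$. Reflection and Liouville's theorem in the variable $\sqrt{\lb-a}$ give
\begin{equation}\label{rep}
G(\lb)=\Pi(\lb)+\frac1\pi\int_a^bh(\xi)\ln\frac{\sqrt{\lb-a}-\sqrt{\xi-a}}{\sqrt{\lb-a}+\sqrt{\xi-a}}\,d\xi,\qquad h=\partial_\eta\Re G(\xi+i0).
\end{equation}
Here $\Pi$ is an odd polynomial in $\sqrt{\lb-a}$, linear in $\mathbf p_1-\mathbf p_2$. Thus $\Re G=\Re\Pi-\mathcal Gh$, where $\mathcal G h$ is a Green potential in $\C\setminus(-\infty,a]$. The energy $\langle\mathcal Gh,h\rangle$ is the Dirichlet integral of $\mathcal Gh$ over the upper half plane. Hence
\begin{equation}\label{CS}
|\langle v,h\rangle|\le C_v\langle\mathcal Gh,h\rangle^{1/2}\qquad\mbox{if $v$ is a smooth odd function of }\sqrt{\xi-a}.
\end{equation}
The staircase is increasing, so $h\,\Re G\ge0$ on $(a,b)$. Therefore $\langle\mathcal Gh,h\rangle\le\langle\Pi,h\rangle$, and
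\begin{equation}\label{energy}
\langle\mathcal Gh,h\rangle^{1/2}\le C|\mathbf p_1-\mathbf p_2|.
\end{equation}
This proves uniqueness and the Lipschitz bound.

For existence we seek $G=S-S_0(x,\cdot)$ in the form (\ref{rep}). Take $c=x$ in (\ref{stair}) and keep the part of the staircase with $|y-x|\le r_1$. Extend it by horizontal rays at both ends. The result is the graph $\{(w,h):w\in\partial\mathcal B_\xi(h)\}$ of a convex function $\mathcal B_\xi$ with $\mathcal B_\xi(0)=0$. This function is uniformly Lipschitz on an interval whose endpoints are in $L^2(a,b)$ as functions of $\xi$, and it is $+\infty$ outside. By weak compactness, the functional of Lax--Levermore type
\[
\tfrac12\langle\mathcal Gh,h\rangle-\langle\Pi,h\rangle+\int_a^b\mathcal B_\xi(h(\xi))\,d\xi
\]
has a minimizer in $L^2(a,b)$. The minimality condition says that $(\Re G,h)$ lies on the extended staircase for almost every $\xi$.

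It remains to show that the rays are not used. The bound (\ref{energy}) holds independently of $r_1$. By (\ref{CS}) and (\ref{ratio}), $|\Re G|\le C\,\Re\sqrt\lb$ on a fixed large circle. So there is $r_0$, independent of $r_1$, with $w_{x+r_0}\le0\le w_{x-r_0}$ on that circle. Choose $r_1>r_0$. At real points where $w_{x+r_0}>0$ we have $h_{x+r_0}\ge0$, by monotonicity. Hence $(w_{x+r_0})_+$ is subharmonic, and $w_{x+r_0}\le0$ in the disk. At almost every real zero of $w_{x+r_0}$ it follows that $h_{x+r_0}\le0$. Together with the same argument for $x-r_0$, this places $(\Re G,h)$ on the part $|y-x|\le r_0$ of the staircase.

Outside the closure of the range of $u_0$, $G$ continues analytically across $\R$ from either side. There one equation in (\ref{stair}) is automatic and the other defines a continuous label.
\end{proof}

\subsection{Continuity of the label}

For non-real $\lb$, the function $c\mapsto w_c(\lb)$ decreases strictly from $+\infty$ to $-\infty$. We define $y(\lb)$ as its zero.

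\begin{lemma}\label{lemcont}
After a change on a null subset of $\R$, the label is continuous on $\C$.
\end{lemma}

\begin{proof}
By (\ref{stair}), $w_c$ is subharmonic where it is positive and superharmonic where it is negative. So every component of $\{w_c\neq0\}$ is unbounded. For almost every $\xi$ with $y(\xi)\ne c$, the sign of $w_c(\xi+i\eta)$ for small $\eta>0$ is that of $y(\xi)-c$. Such a point $\xi$ can therefore be joined to a fixed large semicircle by an arc in the upper half plane on which $w_c$ has this sign. Arcs with opposite signs do not meet. On the semicircle, $w_c/\Re\sqrt\lb$ is real analytic by (\ref{ratio}), so it changes sign finitely often. Hence, up to a null set, $y-c$ changes sign finitely often in $[a,b]$. Since $c$ is arbitrary, $y$ has essential one-sided limits everywhere.

Suppose that $y(\lb_*-)<y(\lb_*+)$; the opposite case is symmetric. By (\ref{stair}) and the continuity of $w_c$, we have $u_0\ge\lb_*$ between the two limits. Choose $c$ strictly between them with $u_0(c)>\lb_*$. For $0<\pm(\xi-\lb_*)<r$, with $r$ small, we have $\pm w_c\ge0$ and $\pm h_c\ge c_0>0$. As $v\downarrow0$ this gives
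\[
0\le w_c(\lb_*+v)-w_c(\lb_*-v)=\frac1\pi\int_{-r}^rh_c(\lb_*+\mu)\ln\Big|\frac{\mu-v}{\mu+v}\Big|d\mu+\bigO(v)\le-c_1v\ln\frac1v+\bigO(v)
\]
with $c_1>0$, which is impossible. So $y$ is continuous on $\R$.

Now let $\lb_*\in\R$ and $c>y(\lb_*)$. Either $w_c(\lb_*)<0$, or we have $w_c\le0$ and $h_c\le-c_0<0$ on a real neighborhood of $\lb_*$. In the second case Poisson's formula gives $\partial_\eta w_c<0$ in a small upper half disk. In both cases $y(\lb)<c$ for non-real $\lb$ near $\lb_*$. The bound from below is obtained in the same way.
\end{proof}

\subsection{The contacts}\label{seccont}

If $\xi$ is not a contact and $c=y(\xi)$, then $w_c$ or $h_c$ vanishes on a real neighborhood of $\xi$. So $S-S_0(c,\cdot)$ continues analytically across $\R$ there, from either side. Now let $\lb_*$ be a contact, with $y_*=y(\lb_*)$, and put $\mu=\lb-\lb_*$.

\subsubsection*{Turning contacts}
Let $\sigma=-{\rm sgn}\,u_0'(y_*)$. The Langer variable $\zeta_0(y,\lb)$, defined by
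\[
\tfrac23\zeta_0^{3/2}=\sigma\int_{f(\lb)}^yp\,dy',
\]
is analytic near $(y_*,\lb_*)$. It equals $\lb-u_0(y)$ times a factor which is positive for real arguments. For real $y$, $\Im\zeta_0$ has the sign of $\eta$. We put
\[
\rho(\lb)=S_0(y,\lb)-\tfrac23\sigma\zeta_0(y,\lb)^{3/2},\qquad\varphi=\sigma(S-\rho).
\]
The function $\rho$ does not depend on $y$; it is what we denoted by $S_0(f(\lb),\lb)$. On the upper side of $\R$, Definition \ref{defS}(b) becomes
\begin{equation}\label{sign}
\Re\varphi=\tfrac23(\zeta_0)_+^{3/2}\ge0,\qquad\Im\varphi'=(-\zeta_0)_+^{1/2}\,\partial_\lb\zeta_0\ge0,\qquad\mbox{at }y=y(\xi).
\end{equation}
Thus $\varphi'^2$ is locally of class $H^1$ and real on $\R$. It is therefore analytic near $\lb_*$, as in \cite{DKM}, and by (\ref{sign}) it vanishes at $\lb_*$. Suppose that it is not identically zero, so that $\varphi'\sim c\mu^{n/2}$. Then $\lb_*$ is an isolated contact. The inequalities (\ref{sign}) force $n\equiv0\pmod4$ if there is a band on both sides, $n\equiv2\pmod 4$ if there is a gap on both sides, and $n\equiv1\pmod 4$ otherwise.

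\subsubsection*{Extremal contacts}

\begin{lemma}\label{lemextr}
At an extremal contact, $S-S_0(y_*,\cdot)=ic+\mu^{3/2}v(\mu)$ in the upper half plane, with $c$ real and $v$ real analytic. The contact is isolated, with a band on its left and a gap on its right.
\end{lemma}

\begin{proof}
Choose a coordinate $s$ with $u_0=\lb_*\pm s^2$ and $dy=\chi(s)ds$, $\chi(0)>0$. There are two turning points for $\mu>0$ at a minimum, and for $\mu<0$ at a maximum. Split $\chi$ into its even and odd parts. The integrals of $p$ from $y_*$ to the two turning points then take the form $\pm\alpha+\mu^{3/2}\alpha_1$ at a minimum and $\pm i\alpha+\mu^{3/2}\alpha_1$ at a maximum. Here $\alpha,\alpha_1$ are real analytic in $\mu$, and $\alpha=\frac\pi4\chi(0)\mu+\dots$. Let $\hat S=S-S_0(y_*,\cdot)-\mu^{3/2}\alpha_1$, and put $\mathcal F=\hat S'/\alpha'$ at a minimum, $\mathcal F=i\hat S'/\alpha'$ at a maximum.

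By what we have already shown, $\mathcal F$ is continuous up to $\R$ for small $\mu\ne0$. By (\ref{stair}), it is imaginary on the side without turning points. At each point of the other side it is real or has real part $\pm1$. So $\cos\pi\mathcal F$ extends analytically to a punctured disk. (A similar device is used for constrained equilibrium measures in \cite{BGG}.) We have $h_{y_*}=\bigO(\ln|\mu|^{-1})$ at a minimum and $h_{y_*}=\bigO(1)$ at a maximum. In both cases the Cauchy integral for $\hat S'$ gives $|\Im\mathcal F|\le C\ln\eta^{-1}$. The mean value inequality for $\ln|\cos\pi\mathcal F|$ on disks of radius $|\mu|/2$ now shows that $\cos\pi\mathcal F$ is meromorphic at $\mu=0$.

Suppose that it has a pole of order $j\geq1$. Then $\mathcal F=\pm\frac{ij}\pi\ln\mu$ plus an analytic function. Let $\mu\uparrow0$. At a minimum we get $|h_{y_*}|=\frac j4\chi(0)\ln|\mu|^{-1}+\bigO(1)$. But (\ref{stair}) gives
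\[
|h_{y_*}|=\tfrac12\chi(0)\,{\rm arsinh}\big(|s|/\sqrt{|\mu|}\big)+\bigO(1),
\]
where the coordinate $s$ of the label tends to $0$. This is a contradiction. At a maximum, $\hat S'=c_0\ln\mu+c_1+o(1)$ with $c_0\neq0$ and $c_0,c_1$ real. Then $h_{y_*}\to-\pi c_0$ and $w_{y_*}\sim c_0\mu\ln|\mu|$ have opposite signs, again contradicting (\ref{stair}).

So $\mathcal F$ has a finite limit at $\mu=0$, and this limit is imaginary. The alternative $\Re\mathcal F=\pm1$ is therefore excluded for small $\mu$. It follows that $\hat S'/\sqrt\mu$ is real on both sides and $\bigO(|\mu|^{-1/2})$, hence analytic. This is the stated form. Solving (\ref{stair}) gives $y(\xi)-y_*=\bigO(\mu)$, so that $\xi-u_0(y(\xi))=\mu+\bigO(\mu^2)$.
\end{proof}

We can now exclude $\varphi'\equiv0$ at a turning contact. In that case the contacts would fill an interval. The set of contacts is compact, so a maximal such interval has an endpoint, which is a non-isolated contact. This must be a turning contact with $\varphi'\equiv0$, and then the interval extends beyond it. Hence all contacts are isolated, there are finitely many, and the table in the introduction is complete.

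\section{Asymptotic analysis as $\e\to0$}

In this section $(x_*,t_*)$ is a point of defect at most $2$, and $\delta=\bigO(\e^{4/7})$. Let $\Psi(x,t,\lb)$ be the fundamental matrix of (\ref{Lax}) for the vector $(\psi,\e\psi_x)^T$, with $\Psi(0,0,\lb)=I$. It is entire in $\lb$ and has determinant $1$. We approximate it by an outside parametrix, and by local parametrices in disks of small fixed radius $r$ about the contacts. They are compared on the annuli $r/2\le|\lb-\lb_*|\le r$. We use the matrices
\[
\sigma_3=\mat100{-1},\qquad J=\mat01{-1}0,\qquad N=\frac1{\sqrt2}\mat11{-1}1e^{-\frac{\pi i}4\sigma_3}.
\]

\subsection{The finite-gap model}\label{secM}

\subsubsection*{RH problem for $M=M(\lb;z)$}
\begin{itemize}
\item[(a)] $M$ is analytic off $(-\infty,\beta_{2g}]$, and $M=\bigO(|\lb-\beta_j|^{-1/4})$ at the endpoints.
\item[(b)] $M_+=M_-J$ on $\Sigma$, and $M_+=M_-e^{2\pi iz_j\sigma_3}$ on the $j$-th gap.
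\item[(c)] $M=\big(I+M_1\lb^{-1}+\bigO(\lb^{-2})\big)\lb^{-\sigma_3/4}N$ as $\lb\to\infty$.
\end{itemize}
A real M\"obius transformation and a constant left factor turn this Riemann--Hilbert (RH) problem into the one solved by theta functions in \cite[Section 4]{DKMVZ}. It has a unique solution for every $z\in\R^g/\mathbb Z^g$, smooth in $z$, with $\det M=1$. By uniqueness, $Me^{\pi i\sigma_3/4}$ takes conjugate values at conjugate points.

Let $z$ depend on $x$ as in (\ref{z}). The jumps of $Me^{-\delta x\,\Omega_0\sigma_3/\e}$ do not depend on $x$, so Liouville's theorem gives
\begin{equation}\label{LaxM}
\e\partial_xM=\mathcal UM+\Omega_0M\sigma_3,\qquad\mathcal U=\mat{M_{1,12}}{1}{\lb-\frac12\bar u-2M_{1,11}}{-M_{1,12}}.
\end{equation}
For a matrix $Z$, write $\mathcal V(Z)=4Z_{11}-2Z_{12}^2$. The next order of (\ref{LaxM}) at infinity gives
\begin{equation}\label{W}
W(z):=\mathcal V(M_1)=\bar u-2\e\partial_xM_{1,12}.
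\end{equation}
By (\ref{LaxM}), the first row of $Me^{-\delta x\,\Omega_0\sigma_3/\e}$ solves $\e^2\psi_{xx}+W\psi=\lb\psi$. Up to factors independent of $x$, its entries are the two branches of a Baker--Akhiezer function. So $W$ is a finite-gap potential with spectrum $\Sigma$, and (\ref{IM}) is the Its--Matveev formula; see \cite[Chapter 1]{GH} and \cite{DVZ}.

The function $\sqrt{\mathcal R}M_{11}M_{12}$ is a polynomial of degree $g$, and $P_0$ has one zero in each open gap. We define
\begin{equation}\label{ej}
e_j(z)=\lim_{\lb\to\beta_j}M_{11}M_{12}/\Omega_0'.
\end{equation}
From (\ref{LaxM}) we get $M_{11}M_{12}-\Omega_0'=-\frac12\e\partial_x{\rm tr}(\sigma_3M^{-1}M')$. By polynomial interpolation, $e_j-1$ is $\e\partial_x$ of a bounded function. In particular $e_j$ has mean $1$.

\subsection{Outside parametrix}\label{secout}

The functions $\mathsf p^{-1/2}\exp(\mp\e^{-1}\int\mathsf p\,dx)$ solve the first equation in (\ref{Lax}) if
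\[
\mathsf p^2+\e^2\mathsf p^{1/2}(\mathsf p^{-1/2})_{xx}=\lb-u.
\]
This has a formal solution $\mathsf p=\sqrt{\lb-u}\,(1+\sum_{j\ge1}\e^{2j}\mathsf p_j)$, where $\mathsf p_j=\bigO(\lb^{-j-1})$ is a polynomial in $(\lb-u)^{-1}$ and the $x$-derivatives of $u$. The standard construction of the hierarchy \cite[Chapter 1]{GH} gives, as formal series at $\lb=\infty$,
\begin{equation}\label{B}
B=\mbox{polynomial part of }\ (-4)^m\lb^{m+1/2}/\mathsf p,\qquad\mathsf p_t=(B\mathsf p)_x .
\end{equation}
Let $p_\e$ be a truncation of $\mathsf p$ at a high order, and let
\[
F=\mat10{-\e\partial_xp_\e/(2p_\e)}1p_\e^{-\sigma_3/2}N.
\]
Then
\begin{equation}\label{conn}
d(F^{-1}\Psi)=\big(-\e^{-1}p_\e\,(dx+B\,dt)\,\sigma_3+\mathcal E\big)F^{-1}\Psi .
\end{equation}
For fixed $\e$ we have $\mathcal E=\bigO(\lb^{-n_0})$ as $\lb\to\infty$, uniformly on strips $|t|\le t_0$. The exponent $n_0$ can be made as large as we wish. At $t=0$ the $dx$-component of $\mathcal E$ is $\bigO(\e(1+|\lb|)^{-n_0})$ uniformly in $\e$, wherever $|\lb-u_0|$ is bounded below.

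Let $\chi_\infty(\lb)$ be a smooth radial cut-off, equal to $0$ on a large disk and to $1$ near infinity. Put
\[
H(y,\lb)=\mathcal S(\lb)-S_0(y,\lb)-\chi_\infty(\lb)\int_x^y(p_\e-p)\,dy',
\]
with $p_\e$ taken at $t=0$. For the rest of this section, $y(\lb)$ denotes the real solution of $\Re H(y,\lb)=0$, and $H$ stands for $H(y(\lb),\lb)$.

Outside the disks of radius $r/2$, this label extends smoothly across $\R$. In a gap this follows from the implicit function theorem, since $\partial_y\Re H=-\Re p<0$. On a band we first divide by $|\eta|$; the quotient is smooth, and its $y$-derivative on $\R$ is $-1/(2|p|)$. On the support of $\chi_\infty$ we divide by $\Re\sqrt\lb$ and use (\ref{ratio}). The same formula shows that $y$ and $\nabla y$ grow at most like a fixed power of $|\lb|$, uniformly in $\e$. Where $\chi_\infty=0$, the new label is within $\bigO(\delta)$ of the old one. So $|\lb-u_0(y(\lb))|$ is bounded below.

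We define
\begin{equation}\label{out}
\Phi^{(\infty)}(\lb)=M(\lb;z)\,e^{-H\sigma_3/\e}\,(F^{-1}\Psi)(y(\lb),0,\lb).
\end{equation}
This matrix has no jump on $\R$. Indeed, on the bands $F_+=F_-J$ and $H_+=-H_-$. On the $j$-th gap $H_\pm=\pm\pi i\e z_j$, and $H=0$ to the right of $\beta_{2g}$.

The matrix (\ref{out}) depends on $\bar\lb$ only through $y(\lb)$ and $\chi_\infty$. By (\ref{conn}), the terms of order $\e^{-1}$ cancel in its $y$-derivative, leaving $\mathcal E$ and $\e^{-1}(1-\chi_\infty)(p_\e-p)\sigma_3$. We have $p_\e-p=\bigO(\e^2)$, and $e^{-H\sigma_3/\e}$ is unitary. For $n_0$ large we conclude that
\begin{equation}\label{dbar}
\bar\partial\Phi^{(\infty)}\,(\Phi^{(\infty)})^{-1}=\bigO\big(\e(1+|\lb|)^{-4}\big).
\end{equation}

\begin{lemma}\label{leminf}
For fixed $x,t,\e$ there is a constant unipotent matrix $C$ such that
\[
C^{-1}\Psi(x,t,\lb)\Phi^{(\infty)}(\lb)^{-1}=I+R_1\lb^{-1}+\bigO(\lb^{-2})\qquad\mbox{as }\lb\to\infty.
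\]
Moreover,
\begin{equation}\label{recover}
u(x,t,\e)=\mathcal V(M_1+R_1)=\bar u-2\e\partial_x(M_1+R_1)_{12}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{B}) and Definition \ref{defS}(a),
\[
\Xi:=\int_0^t(Bp_\e)(x,t',\lb)\,dt'-\big(\mathcal S(\lb)-S_0(x,\lb)\big)=\Xi_1\lb^{-1/2}+\bigO(\lb^{-3/2}).
\]
Since $\partial_x\Xi=p_\e(x,t,\lb)-\Omega_0+\bigO(\lb^{-3/2})$, we have $\partial_x\Xi_1=-\frac12(u-\bar u)$.

Let $\lb$ be large and non-real. From $(x,t)$, follow the curve $dx/dt=-\Re(Bp_\e)/\Re p_\e$ to the line $t=0$. Its slope is $\bigO(|\lb|^m)$ by (\ref{ratio}). Then continue along $t=0$ to $y(\lb)$. The form $p_\e(dx+B\,dt)$ is closed up to a high negative power of $\lb$. By Stokes' theorem, its integral along this path from $(y(\lb),0)$ to $(x,t)$ is $H+\Xi+\bigO(\lb^{-3})$. The real part of its primitive is monotone on one piece of the path and constant on the other. Since $\Re H=0$, it stays bounded. Variation of constants in (\ref{conn}) now gives
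\[
\Psi(x,t,\lb)\Phi^{(\infty)}(\lb)^{-1}=F(x,t,\lb)\,e^{-\Xi\sigma_3/\e}M^{-1}+\bigO(\lb^{-2}).
\]
A direct expansion shows that $Fe^{-\Xi\sigma_3/\e}=C\big(I+Z\lb^{-1}+\bigO(\lb^{-2})\big)\lb^{-\sigma_3/4}N$, with
\[
C=\mat10{\Xi_1/\e}1,\qquad Z_{12}=\frac{\Xi_1}\e,\qquad Z_{11}=\frac u4+\frac{\Xi_1^2}{2\e^2}.
\]
Hence $R_1=Z-M_1$, and both identities follow.
\end{proof}

\subsection{Local parametrices}

In the disk about a contact $\lb_*$ we construct an analytic invertible matrix $\Phi_*$ such that $K=\Phi_*(\Phi^{(\infty)})^{-1}$ is close to $I$ on the annulus. We put $\Theta=\Im(\mathcal S-S_0(y_*,\cdot))(\lb_*+i0)$. Upper and lower signs refer to the upper and lower half planes.

\subsubsection{Reduction to model problems at a turning contact}

Let $J_\sigma=I$ if $\sigma=1$, and $J_\sigma=J$ if $\sigma=-1$. Define
\[
\phi=\sigma(\mathcal S-\rho\mp i\Theta),\qquad\check M=Me^{\mp i\Theta\sigma_3/\e}J_\sigma^{-1},
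\]
and write $\phi_*$ for $\phi$ at $\delta=0$. In the disk, $\check M$ has the jump $J$ on $\Sigma$ and no other jump. Let $\Lambda=\bigl(\begin{smallmatrix}1&0\\ \mp1&1\end{smallmatrix}\bigr)$ in narrow sectors with vertex $\lb_*$ on both sides of $\Sigma$, and $\Lambda=I$ elsewhere.

We call a matrix function \emph{triangular} if it is analytic and invertible off $\R$, is locally bounded up to $\R$, and has the jump $\bigl(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\bigr)$ there. The standard local models take this form when their lenses are closed. Their asymptotics may be stated with sectors as narrow as we wish. The first example is the Airy model \cite{DKMVZ}, a triangular fundamental matrix of Airy's equation with
\begin{equation}\label{YA}
Y_{\rm Ai}(\zeta)\Lambda=\zeta^{-\sigma_3/4}N\big(I+\bigO(\zeta^{-3/2})\big)e^{-\frac23\zeta^{3/2}\sigma_3},\qquad\zeta\to\infty.
\end{equation}
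Here the sectors lie along the negative axis.

\begin{lemma}\label{lemV}
There is a triangular matrix $V$ in the disk such that, on the annulus,
\[
\Phi^{(\infty)}V\Lambda=(I+\bigO(\e))\check Me^{-\phi\sigma_3/\e}.
\]
\end{lemma}

\begin{proof}
Let $\sigma=1$. The substitution $\psi=(\partial_y\zeta_0)^{-1/2}w(\zeta_0)$ turns the Schr\"odinger equation at $t=0$ into $\e^2w''=(\zeta_0+\e^2v)w$. Here $v(\zeta_0,\lb)$ is analytic in a fixed neighborhood of $(0,\lb_*)$. The Liouville--Green theorem \cite[Chapter 6, Theorem 11.1]{O} provides three solutions, analytic in $\lb$, with
\[
w_j={\rm Ai}\big(\e^{-2/3}e^{-2\pi ij/3}\zeta_0\big)(1+\bigO(\e)),\qquad j=0,\pm1,
\]
and likewise for the derivatives. These estimates hold uniformly on compact subsets of a fixed disk slit along $\arg\zeta_0=\pi+2\pi j/3$. The three Wronskians agree with those of the Airy functions up to factors $1+\bigO(\e)$. After multiplying each $w_j$ by an analytic factor $1+\bigO(\e)$, they agree exactly. The $w_j$ then satisfy the same linear relation as the Airy functions. Arranging them as in $Y_{\rm Ai}$, we obtain a triangular $V$ with
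\begin{equation}\label{Vas}
\Psi(y,0,\lb)V\Lambda=F\,J_\sigma^{-1}(I+\bigO(\e))\,e^{-\frac2{3\e}\zeta_0^{3/2}\sigma_3}.
\end{equation}
This holds for real $y$ with $|\zeta_0|\ge c$, provided that $|\arg\zeta_0|\le\pi-c$ where $\Lambda=I$ and $|\arg\zeta_0|\ge\pi/2$ where $\Lambda\ne I$. The case $\sigma=-1$ follows by reflecting $y$, because $\sigma_3N=iNJ$.

By Lemma \ref{lemcont}, $y(\lb)$ is close to $y_*$ on the annulus if $r$ is small. There $\zeta_0(y(\lb),\lb)$ is negative on $\Sigma$, positive on $\R\setminus\Sigma$, and non-real elsewhere. So (\ref{Vas}) applies at $y=y(\lb)$ if the sectors are narrow. Finally, $H=\pm i\Theta+\sigma(\phi-\frac23\zeta_0^{3/2})$ is imaginary. Substituting (\ref{Vas}) into (\ref{out}) gives the result.
\end{proof}

It therefore suffices to find a triangular $Y$ in the disk such that, on the annulus,
\begin{equation}\label{match}
Y\Lambda=\check M(I+\Delta)e^{-\phi\sigma_3/\e}
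\end{equation}
with $\Delta$ small. Then $\Phi_*=YV^{-1}$ is analytic, and $K=I+\check M\Delta\check M^{-1}+\bigO(\e)$.

At an endpoint $\beta_j$ we use a real conformal map $\zeta(\lb)$ which vanishes at $\beta_j$ and is positive on the gap. We write the formulas for $\zeta'>0$. If $\zeta'<0$, one multiplies both the model and $N$ on the right by $\sigma_3$; this restores the jumps and does not change the diagonal part of $\Delta$. The matrix $\check MN^{-1}\zeta^{\sigma_3/4}$ has no jump and is $\bigO(|\zeta|^{-1/2})$, so it is analytic. Define $\alpha_j\neq0$ by $\partial_x\phi=\alpha_j\zeta^{1/2}(1+\bigO(\zeta))$. Since $(\check M\sigma_3\check M^{-1})_{12}=-2\sigma M_{11}M_{12}$, formula (\ref{ej}) gives
\begin{equation}\label{res}
\Res_{\beta_j}\big(\zeta^{-1/2}\check M\sigma_3\check M^{-1}\big)_{12}=-\alpha_j\,e_j(z).
\end{equation}

\subsubsection{Turning contacts of order $1$}

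Write $\phi_*=\frac23\zeta^{3/2}$ and $\phi-\phi_*=\zeta^{1/2}\kappa_j(\lb)$. The function $\kappa_j$ is real analytic and linear in $(\delta x,\delta t)$. Take
\[
Y=\check MN^{-1}(\e^{-2/3}\zeta)^{\sigma_3/4}\,Y_{\rm Ai}\big(\e^{-2/3}(\zeta+\kappa_j)\big).
\]
On the annulus, $\frac23(\zeta+\kappa_j)^{3/2}=\phi+\frac14\kappa_j^2\zeta^{-1/2}+\bigO(\delta^3)$. So (\ref{match}) holds with
\begin{equation}\label{D1}
\Delta=-\frac{\kappa_j^2}{4\e}\zeta^{-1/2}\sigma_3+\bigO(\e+\delta+\delta^4\e^{-2}).
\end{equation}
The quadratic forms in (\ref{Cterm}) are
\begin{equation}\label{qj}
q_j=-\tfrac12\alpha_j\,\kappa_j(\beta_j)^2
\end{equation}
at these endpoints, and $q_j=0$ at extremal and singular ones.

\subsubsection{Extremal contacts}

Here no model problem is needed. By Lemma \ref{lemextr}, $\mathcal S-S_0(y_*,\cdot)\mp i\Theta=\mu^{3/2}v+\mu^{1/2}\kappa$, with $\kappa=\bigO(\delta)$ analytic. The implicit function theorem, applied to $(y_0-y_*)/\mu$, gives an analytic function $y_0(\lb)=y_*+\bigO(\mu)$ with $\int_{y_*}^{y_0}p\,dy=\mu^{3/2}v$. Then $y_1=y_0+\mu^{1/2}\kappa/p(y_0,\lb)$ is analytic too. With $\check M=Me^{\mp i\Theta\sigma_3/\e}$, we set
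\[
\Phi_*=\check MN^{-1}\big(\lb-u_0(y_0)\big)^{\sigma_3/4}\,\Psi(y_1,0,\lb).
\]
This is analytic, because $u_0$ is analytic and $\lb-u_0(y_0)=\mu+\bigO(\mu^2)$.

For $\lb$ in the annulus, $y_0$, $y_1$ and $y(\lb)$ are within $\bigO(r)$ of $y_*$. For $y(\lb)$ this follows from (\ref{ratio}) in the variable $\mu$. In that region $p=\sqrt\mu\,(1+\bigO(r))$, so $S_0$ is close to an affine function of $y$. We can therefore join $y(\lb)$ to $y_1$ by a path which $S_0$ maps to a segment. Moreover,
\[
S_0(y_1,\lb)=\mathcal S\mp i\Theta+\tfrac12p_y(y_0,\lb)(y_1-y_0)^2+\bigO(\delta^3),
\]
so $\Re S_0$ varies by $\bigO(\delta^2)=\bigO(\e)$ along the path. Integrating (\ref{conn}) along it gives
\begin{equation}\label{D0}
K=I-\frac{p_y(y_0,\lb)(y_1-y_0)^2}{2\e}\,\check M\sigma_3\check M^{-1}+\bigO(\e+\delta+\delta^4\e^{-2}).
\end{equation}
Since $p_y(y_0,\lb)$ is $\sqrt\mu$ times an analytic function, the explicit term is analytic in the disk.

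\subsubsection{Contacts of order $5$}

We use the following result of Claeys and Vanlessen \cite{CV1,CV2}. For $(X,T)$ in a complex neighborhood of $\R^2$ there is a triangular matrix $Y_{\rm I}(\zeta;X,T)$, analytic in $X$ and $T$, such that
\begin{equation}\label{YI}
Y_{\rm I}\Lambda=\zeta^{-\sigma_3/4}N\big(I+Q\sigma_3\zeta^{-1/2}+\bigO(\zeta^{-1})\big)e^{-\left(\frac1{105}\zeta^{7/2}-\frac T3\zeta^{3/2}+X\zeta^{1/2}\right)\sigma_3},\qquad Q_X=U,
\end{equation}
as $\zeta\to\infty$, locally uniformly in $(X,T)$.

Define $\zeta(\lb)$ by $\phi_*=\zeta^{7/2}/105$, and write
\[
\partial_x\phi=\zeta^{1/2}\big(\alpha_i+b_0(\lb)\zeta\big),\qquad\partial_t\phi=\zeta^{1/2}\big(\tilde\alpha_i+b_1(\lb)\zeta\big),
\]
with $b_0,b_1$ real analytic. The constants in Theorem \ref{th2} are
\begin{equation}\label{a234}
a_2=\alpha_i,\qquad a_3=-\frac{\tilde\alpha_i}{\alpha_i}=-\frac{P_m(\beta_i)}{P_0(\beta_i)},\qquad a_4=-3\big(b_1+a_3b_0\big)(\beta_i).
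\end{equation}
Thus $a_3$ is the Whitham velocity of $\beta_i$. For $m=1$ we have $a_4\ne0$, since otherwise $P_1+a_3P_0$ would have a double zero at $\beta_i$ in addition to a zero in each gap.

Put $\tilde T(\lb)=-3\e^{-4/7}(b_0\,\delta x+b_1\,\delta t)$. In the limit of Theorem \ref{th2}, $\tilde T(\beta_i)=T+\bigO(\e^{2/7})$. If $r$ is small, $(X,\tilde T(\lb))$ stays in a compact set on which (\ref{YI}) holds. Take
\[
Y=\check MN^{-1}(\e^{-2/7}\zeta)^{\sigma_3/4}\,Y_{\rm I}\big(\e^{-2/7}\zeta;X,\tilde T(\lb)\big).
\]
The exponent in (\ref{YI}) is then exactly $\phi/\e$, and
\begin{equation}\label{D5}
\Delta=\e^{1/7}Q(X,\tilde T(\lb))\,\zeta^{-1/2}\sigma_3+\bigO(\e^{2/7}).
\end{equation}

\subsubsection{Contacts of order $4$}

We use the Hastings--McLeod model \cite{BI,CK}. For $s$ in a complex neighborhood of $\R$ there is a triangular matrix $Y_{\rm II}(\zeta;s)$, analytic in $s$, with the following behavior as $\zeta\to\infty$. The matrix $Y_{\rm II}\Lambda$ in the upper half plane and the matrix $Y_{\rm II}\Lambda J$ in the lower half plane both equal
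\[
\Big(I+\frac{Y_1}\zeta+\bigO(\zeta^{-2})\Big)e^{-i(\frac43\zeta^3+s\zeta)\sigma_3},\qquad Y_1=\frac1{2i}\mat{\mathcal D}{q}{-q}{-\mathcal D},
\]
locally uniformly in $s$. The sectors now lie along both half axes.

By (\ref{sign}) we can write $\phi_*=\pm\frac43i\zeta^3$ with $\zeta$ real, conformal and increasing. Also $\phi-\phi_*=\pm i\zeta\kappa(\lb)$, with $\kappa$ real analytic and linear in $(\delta x,\delta t)$. Let $E=\check M$ in the upper half disk and $E=\check MJ$ in the lower one. Then $E$ is analytic. For $\delta=\bigO(\e^{2/3})$ and $r$ small, take $Y=E\,Y_{\rm II}(\e^{-1/3}\zeta;\e^{-2/3}\kappa)$. This gives
\begin{equation}\label{D4}
K=I+\e^{1/3}\zeta^{-1}EY_1E^{-1}+\bigO(\e^{2/3}).
\end{equation}
For $\sigma=1$, the quantities in Theorem \ref{th3}(b) are
\begin{equation}\label{harmdata}
\gamma=\zeta'(\lb_*),\qquad s=\e^{-2/3}\kappa(\lb_*),\qquad\psi=ie^{-i\Theta/\e}M_{11}(\lb_*+i0;z).
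\end{equation}
By the jump and the symmetry of $M$, the first row of $E(\lb_*)$ is $(-i\psi,\bar\psi)$. Hence
\begin{equation}\label{res4}
\Res_{\lb_*}\big(\zeta^{-1}EY_1E^{-1}\big)_{12}=\gamma^{-1}\big(\mathcal D(s)|\psi|^2-q(s)\,\Im\psi^2\big).
\end{equation}

\subsubsection{Contacts of order $2$}\label{secsol}

Let $\sigma=1$ and $\delta=\bigO(\e|\ln\e|)$. Here $\Lambda=I$. Write $2\phi_*=\zeta^2$, with $\gamma=\zeta'(\lb_*)>0$. Then $2\phi=(\zeta+\kappa)^2+\ell-\kappa^2$, where $\kappa=\bigO(\delta)$ is real analytic. The monic Hermite polynomials of degrees $k$ and $k-1$, with their Cauchy transforms, give a triangular matrix
\[
Y_{\rm H}(v)=\mat{1+\bigO(v^{-2})}{\frac{i\,k!}{2^{k+1}\sqrt\pi}\,v^{-1}+\bigO(v^{-3})}{\bigO(v^{-1})}{1+\bigO(v^{-2})}v^{k\sigma_3}e^{-v^2\sigma_3/2},\qquad v\to\infty.
\]
Its $21$-entry vanishes if $k=0$. Choose $k$ as in Theorem \ref{th3}(c), so that $k$ is bounded, and put
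\[
A=\frac{k!}{2^{k+1}\sqrt\pi}\,\e^{k+1/2}e^{-\ell/\e}.
\]
Then $A=\bigO(\e^{-1/2})$, and $A^{-1}=\bigO(\e^{-1/2})$ if $k\ge1$. On the annulus we obtain
\begin{equation}\label{herm}
(\e^ke^{-\ell/\e})^{\sigma_3/2}\,Y_{\rm H}\Big(\frac{\zeta+\kappa}{\sqrt\e}\Big)=\mat1{iA/\zeta}01\zeta^{k\sigma_3}\big(I+\bigO(\e^{1/2}\ln^2\e)\big)e^{-\phi\sigma_3/\e}.
\end{equation}
Indeed, the diagonal errors are $\bigO(\e\ln^2\e)$, the $12$-error is $\bigO(A\e\ln^2\e)$, and the $21$-error is $\bigO(\e/A)$ if $k\ge1$.

To match (\ref{herm}) we replace $M$ everywhere by a matrix $M^\sharp$. It has the same jumps, endpoint behavior and normalization as $M$, and is such that
\begin{equation}\label{Esharp}
E=\check M^\sharp\zeta^{-k\sigma_3}\mat1{-iA/\zeta}01\quad\mbox{is analytic at }\lb_*.
\end{equation}
Then $E$ times the left-hand side of (\ref{herm}) satisfies (\ref{match}) with $\Delta=\bigO(\e^{1/2}\ln^2\e)$. All earlier estimates remain valid, provided that $\det M^\sharp=1$ and that $M^\sharp$ obeys the same bounds as $M$ away from $\lb_*$.

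We construct $M^\sharp$ in two steps. Let $\mathsf b$ be analytic off $\R$, with $\mathsf b(\bar\lb)=\overline{\mathsf b(\lb)}$ and $\mathsf b(\infty)=1$, such that $-\ln|\mathsf b|$ is the Green function of $\C\setminus\Sigma$ with pole $\lb_*$. We have $\mathsf b_+\mathsf b_-=1$ on $\Sigma$. We define $\mathbf h\in\R^g/\mathbb Z^g$ by $\mathsf b_+=\mathsf b_-e^{-2\pi i\mathbf h_j}$ on the $j$-th gap. Let $M^{(k)}$ be $M(\lb;z+k\mathbf h)\,\mathsf b^{k\sigma_3}$, multiplied on the left by the constant lower unipotent matrix which restores the normalization. It has the jumps of $M(\lb;z)$. The matrix $\check M^{(k)}\zeta^{-k\sigma_3}$ is analytic at $\lb_*$. Let $v_1$ be its first column, and let $d=\det(v_1,v_1')$ at $\lb_*$.

Put $\varkappa=\Re\Omega_0(\lb_*)>0$. From (\ref{LaxM}) we get $\e\partial_xd=2\varkappa d+v_{11}^2$, where $v_{11}$ is the first entry of $v_1(\lb_*)$. By symmetry, $v_{11}^2=-i|v_{11}|^2$. Since $d$ is bounded in $x$,
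\[
d=i\Big(\frac{|\mathsf b'(\lb_*)|}\gamma\Big)^{2k}\mathcal I(z+k\mathbf h),\qquad\mathcal I(z)=\int_0^\infty e^{-2\varkappa v}|M_{11}(\lb_*;z+\nu v)|^2dv .
\]
The function $\mathcal I$ is continuous and positive on the torus.

In the second step we set $M^\sharp=(I+\mathcal N/(\lb-\lb_*))M^{(k)}$, where $\mathcal N$ is the nilpotent map $w\mapsto c\,v_1\det(v_1,w)$ with $v_1=v_1(\lb_*)$. Condition (\ref{Esharp}) reduces to $c=iA\gamma^{-1}(1+cd)$. Its solution is $c=iA/(\gamma\mathcal T)$, where
\[
\mathcal T=1-\frac{iAd}\gamma=1+c_k\e^{k+1/2}e^{-\ell/\e}\,\mathcal I(z+k\mathbf h),\qquad c_k=\frac{k!}{2\sqrt\pi\,\gamma}\Big(\frac{|\mathsf b'(\lb_*)|^2}{2\gamma^2}\Big)^k .
\]
Hence $\mathcal N$ is bounded uniformly in $A>0$ and $z$, as required. Since $\e\partial_xA=-2\varkappa A$, we also find $\mathcal N_{12}=c\,v_{11}^2=-\e\partial_x\ln\mathcal T$.

For fixed $k$, the number $Ae^{\ell/\e}$ does not depend on $x$. So the logarithmic $x$-derivative of $M^\sharp e^{-\delta x\,\Omega_0\sigma_3/\e}$ has no pole at $\lb_*$, and (\ref{LaxM}) and (\ref{W}) hold for $M^\sharp$. The resulting potential is
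\begin{equation}\label{Wsharp}
W^\sharp:=\mathcal V(M_1^\sharp)=\bar u-2\e\partial_xM^\sharp_{1,12}.
\end{equation}
With one contact of order $2$, this equals $W(z+k\mathbf h)+2\e^2\partial_x^2\ln\mathcal T$.

For $\sigma=-1$ the construction is the mirror image. If there are two contacts of order $2$, we carry out the first step for both, and then the second step for each in turn. The second nilpotent factor is analytic and invertible at the first contact, so it preserves (\ref{Esharp}) there. The second integral $\mathcal I$ is again bounded below, because the relevant column solves a system (\ref{LaxM}) with bounded coefficients and has norm bounded below.

\subsection{Final transformation}

For each contact let $\chi_*$ be a smooth cut-off, supported in the disk and equal to $1$ on the disk of radius $r/2$. Define $\Phi=\Phi_*$ in the inner disks, $\Phi=(I+\chi_*(K-I))\Phi^{(\infty)}$ on the annuli, and $\Phi=\Phi^{(\infty)}$ elsewhere. With $C$ from Lemma \ref{leminf}, put
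\[
R(\lb)=C^{-1}\Psi(x,t,\lb)\Phi(\lb)^{-1}.
\]
Let $\varrho\ge\e$ be a bound for $K-I$ on all annuli. In each case above we can take $\varrho\to0$.

\subsubsection*{$\bar\partial$-problem for $R$}
\begin{itemize}
\item[(a)] $R$ is locally Lipschitz on $\C$, and $R=I+R_1\lb^{-1}+\bigO(\lb^{-2})$ as $\lb\to\infty$.
\item[(b)] $\bar\partial R=R\,\mathcal W$. Here $\mathcal W=0$ in the inner disks, $\mathcal W=\bigO(\e(1+|\lb|)^{-4})$ outside the disks, and $\mathcal W=-(K-I)\bar\partial\chi_*+\bigO(\varrho^2+\e)$ on the annuli.
\end{itemize}
Property (b) follows from (\ref{dbar}), which also gives $\bar\partial K=\bigO(\e)$. Since $R$ is bounded, the Cauchy--Pompeiu formula
\[
R(\lb)=I+\frac1\pi\int_\C\frac{R(\lb')\mathcal W(\lb')}{\lb-\lb'}\,d^2\lb'
\]
implies $\sup|R-I|=\bigO(\varrho)$. Therefore
\begin{equation}\label{R1}
R_1=-\frac1\pi\sum_{\lb_*}\int(K-I)\,\bar\partial\chi_*\,d^2\lb+\bigO(\varrho^2+\e).
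\end{equation}
In particular $R_1=\bigO(\varrho)$. A term of $K-I$ which is meromorphic in the disk, with its only pole at $\lb_*$, contributes its residue to (\ref{R1}).

\section{Proof of the results}

\subsection{Proof of Theorem \ref{th1}}

We write $t_0=x$, and use the higher flows as perturbations of the data.

\begin{lemma}\label{lemlip}
The set of points $\mathbf p=(t_0,\dots,t_L)$ of defect at least $d$ is a countable union of sets on which $(t_0,\dots,t_{d-1})$ is a Lipschitz function of $\pi\mathbf p=(t_d,\dots,t_L)$. For $d=L+1$ it is countable.
\end{lemma}

\begin{proof}
There are countably many possible lists of contacts, if we record their orders and whether they are turning or extremal. Consider the points with one given list, of defect at least $d$. Give this set the separable metric
\[
{\rm dist}(\mathbf p,\tilde{\mathbf p})=|\mathbf p-\tilde{\mathbf p}|+\max_{[a,b]}|y-\tilde y|+\sum_i|\lb_i-\tilde\lb_i|,
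\]
where $\lb_i$ and $\tilde\lb_i$ are the contacts. We claim that for each $\mathbf p$ there is an integer $l$ such that $|\tilde{\mathbf p}-\mathbf p|\le l\,|\pi(\tilde{\mathbf p}-\mathbf p)|$ whenever ${\rm dist}(\mathbf p,\tilde{\mathbf p})<1/l$. The lemma follows by sorting the points according to $l$ and cutting each class into countably many sets of diameter less than $1/l$.

If the claim fails, there is a sequence $\mathbf p_l\to\mathbf p$ in this metric such that $(\mathbf p_l-\mathbf p)/\delta_l\to v\ne0$ and $\pi v=0$, where $\delta_l=|\mathbf p_l-\mathbf p|$. Put $G_l=(S_l-S)/\delta_l$. Away from the contacts, the two labels lie in the same well or the same barrier. So $\Re G_l=0$ on the bands and $\Im G_l'=0$ on the gaps. By Lemma \ref{lemex} and reflection, a subsequence of $G_l'$ converges locally uniformly off the contacts, up to $\R$. Call the limit $G'$. Then $\Re G=0$ on the bands, $G'$ is real on the gaps, and
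\begin{equation}\label{Ginf}
G=\sum_{j<d}(-4)^jv_j\lb^{j+1/2}+\bigO(\lb^{-1/2}).
\end{equation}

Near an extremal contact, $G_l'/\sqrt\mu$ is analytic in a fixed disk, and hence so is $G'/\sqrt\mu$. Near a turning contact $\lb_i$ of order $n$, the functions $\varphi_l=\sigma(S_l-\rho)$ involve the same $\rho$ as $\varphi$. The functions $\varphi_l'^2$ are analytic in a fixed disk. By the maximum principle, $(\varphi_l'^2-\varphi'^2)/\delta_l\to2\sigma\varphi'G'$ in this disk. Now $\varphi_l'^2$ has a zero of order $n$ at $\lb_{i,l}$. The $(n-1)$-th derivative of $\varphi'^2$ has a simple zero at $\lb_i$, so $\lb_{i,l}-\lb_i=\bigO(\delta_l)$. The derivatives of $\varphi_l'^2$ of order at most $n-2$ are therefore $\bigO(\delta_l^2)$ at $\lb_i$. Hence $\varphi'G'$ vanishes to order $n-1$, that is,
\begin{equation}\label{Gvan}
G'=\bigO(|\lb-\lb_i|^{n/2-1}).
\end{equation}
If $\lb_i\notin\Sigma$, then $\varphi_l$ continues analytically to the disk and $\Re\varphi_l(\lb_i)=\bigO(\delta_l^2)$. So in that case we also have $\Re G(\lb_i)=0$.

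It follows that $P=G'\sqrt{\mathcal R}$ is a real polynomial. By (\ref{Ginf}) it is non-zero, of degree at most $g+d-1$. We count its zeros. By (\ref{Gvan}), the multiplicity at a contact in $\Sigma$ is at least the defect of that contact. At a contact outside $\Sigma$ it is at least the defect minus one. Suppose that there are $j$ contacts outside $\Sigma$. Removing them from $\R\setminus\Sigma$ leaves $g+j$ bounded intervals, and $\Re G$ vanishes at both ends of each. By Rolle's theorem each interval contains a further zero. So $P$ has at least $g+d$ zeros, a contradiction.
\end{proof}

\begin{lemma}\label{lemshear}
Let $\tau\in\R^L$, and suppose that the derivative of $y\mapsto y^\tau=y+\sum_jC_j\tau_ju_0(y)^j$ is bounded below by a positive constant. Define $u_0^\tau(y^\tau)=u_0(y)$. Then the phase of $u_0^\tau$ at $(x,\mathbf t)$ and the phase of $u_0$ at $(x,\mathbf t+\tau)$ have the same bands, contacts and orders.
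\end{lemma}

\begin{proof}
Let $v(y,s)=u_0^{s\tau}(y)$ for $0\le s\le1$. Let $B_0(\lb,v)$ be the polynomial part of
\[
(\lb-v)^{-1/2}\sum_j(-4)^j\tau_j\lb^{j+1/2}.
\]
Then $B_0(v,v)=-\sum_jC_j\tau_jv^j$. The form $\sqrt{\lb-v}\,(dy+B_0\,ds)$ is closed; this is (\ref{B}) at $\e=0$. Let $S_0^\tau$ be the value at $s=1$ of its primitive which equals $S_0$ at $s=0$. It differs from $\int_0^y\sqrt{\lb-u_0^\tau}\,dy'$ by a function of $\lb$ alone, so we may use it in Definition \ref{defS}.

Integrating at fixed $y$, we get $S_0^\tau-S_0=\sum_j(-4)^j\tau_j\lb^{j+1/2}+\bigO(\lb^{-1/2})$. So condition (a) is the same in the two problems. Integrating along the characteristic $dy=-B_0(v,v)\,ds$, we find that $S_0^\tau(y^\tau,\lb)-S_0(y,\lb)$ is $p^3$ times a real polynomial in $\lb$ and $u_0(y)$. So the two staircases have the same corners, and the functions $\rho$ agree. An unbounded well or barrier gives an infinite step in both, except possibly for two values of $\xi$. Hence condition (b) is also the same, and by uniqueness the phases coincide. The two labels lie in corresponding wells and barriers, and the functions $\varphi$ agree.
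\end{proof}

The last two statements of Theorem \ref{th1} are the cases $d=1$ and $d=2$ of Lemma \ref{lemlip}. For the first statement, suppose that $u_0^\tau$ has defect at least $3$ at some $(x,t)$. By Lemma \ref{lemshear}, so does $u_0$ at $x$ and at the times obtained from $(\tau_1,\tau_2,0,\dots)$ by adding $t$ to the $m$-th entry. Apply Lemma \ref{lemlip} with $d=3$ and $L=\max(2,m)$. If $m\ge3$, then $\tau$ lies on one of countably many Lipschitz curves, parametrized by $t$. If $m\le2$, it lies on one of countably many lines. In both cases these $\tau$ form a null set. This proves Theorem \ref{th1}.

\begin{example}\label{ex}
We show that Theorem \ref{th2} applies to KdV with every value of $g$. Start from $u_0=-\tanh x$. Then $\sigma=1$, and $\rho=-\int_0^\lb\sqrt{\lb-v}\,(1-v^2)^{-1}dv$ for $|\lb|<1$. Fix $0=\beta_0<\dots<\beta_{2g}<1$, and let $\mathcal Q=(\lb-\beta_{2g})^2\sqrt{\mathcal R}$. In $\beta_{2g}<|\lb|<1$, split the Laurent series of $\rho'/\mathcal Q$ as $f_\infty-f_0$, with $f_0$ analytic inside and $f_\infty$ outside. For a real polynomial $P$, put
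\[
S'=\rho'+\mathcal Q\,(f_0+P)=\mathcal Q\,(f_\infty+P),\qquad S(\beta_{2g})=\rho(\beta_{2g}).
\]
A non-zero polynomial orthogonal to $\mathcal Q$ on each gap has $g$ zeros. So there is a unique $P$ of degree $g$, with any prescribed leading coefficient, for which $\varphi'=\mathcal Q(f_0+P)$ has integral zero over each gap.

Let the leading coefficient be large and positive. On a fixed compact subinterval of $(-1,1)$ containing the gaps, $f_0+P$ then has one simple zero in each gap and no others. So $\Re\varphi>0$ on the gaps and $\Im\varphi'>0$ inside the bands. These inequalities persist up to $\pm1$, because $\rho'<0$ on $(0,1)$ and $\Im\rho'<0$ on the upper side of $(-1,0)$. Thus $S$ is the phase at the point $(x,\mathbf t)$ determined by its expansion at infinity. Its only singular contact is $\beta_{2g}$, of order $5$. For large $t$, the vector $\tau=\mathbf t-(t,0,\dots,0)$ satisfies the hypothesis of Lemma \ref{lemshear}. So the KdV datum $u_0^\tau$ has a catastrophe with $g$ phases at $(x,t)$.
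\end{example}

\subsection{Proof of Theorem \ref{th2}}

Here $\delta=\bigO(\e^{4/7})$ and $\varrho=\bigO(\e^{1/7})$. By (\ref{D1}), (\ref{D0}), (\ref{D5}) and (\ref{R1}), $R_1$ is a sum of residues $\mathcal K$, up to an error $\bigO(\e^{2/7})$. Extremal contacts do not contribute. By (\ref{res}) and (\ref{qj}),
\begin{equation}\label{R12}
R_{1,12}=-a_2\e^{1/7}Q(X,T)\,e_i(z)-\frac1{2\e}\sum_jq_j\,e_j(z)+\bigO(\e^{2/7}).
\end{equation}
The first identity in (\ref{recover}) gives
\[
u=W+4R_{1,11}-4M_{1,12}R_{1,12}+\bigO(\varrho^2).
\]
Each $\mathcal K$ is a scalar multiple of the residue of $\zeta^{-1/2}\check M\sigma_3\check M^{-1}$, and it is traceless. If we hold the scalar fixed, (\ref{LaxM}) gives $\e\partial_x\mathcal K=[\mathcal U(\lb_*),\mathcal K]$. The $12$-entry of this equation is
\begin{equation}\label{lin}
4\mathcal K_{11}-4M_{1,12}\mathcal K_{12}=-2\e\partial_x\mathcal K_{12}.
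\end{equation}
Together with (\ref{R12}), this proves (\ref{strong}).

For (\ref{weak}) we use the second identity in (\ref{recover}), which is exact. At fixed $t$ we have $\e\partial_x=a_2\e^{1/7}\partial_X$. Also $q_j/\e=\e^{1/7}(\hat q_j+o(1))$, with $\hat q_j$ independent of $X$. By (\ref{IM}) and (\ref{R12}),
\[
\e^{-2/7}(u-\bar u)=2a_2^2\,\partial_X^2\ln\vartheta(z)+\partial_X\Big(2a_2^2\,Q\,e_i(z)+a_2\sum_j\hat q_j\,e_j(z)+o(1)\Big),
\]
where the $o(1)$ is locally uniform in $X$. Each Fourier mode of $\ln\vartheta(z)$ is either independent of $X$ or oscillates with a frequency proportional to $\e^{-1/7}$. The Fourier series converges absolutely, so the first term tends to $0$ as a distribution. By Section \ref{secM}, each $e_j(z)$ is bounded and tends weakly to $1$. The limit is therefore $2a_2^2Q_X=2a_2^2U$. This proves Theorem \ref{th2}.

\subsection{Proof of Theorem \ref{th3}}

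In case (a), (\ref{D1}) and (\ref{D0}) give $\varrho=\bigO(\e)$, and (\ref{recover}) gives the result.

In case (b) we have $\varrho=\bigO(\e^{1/3})$, and $R_1$ is a sum of residues up to $\bigO(\e^{2/3})$. The endpoints contribute $\mathcal C$, as before. Identity (\ref{lin}) also holds for the residue of (\ref{D4}), with $s$ held fixed. Indeed, $i\partial_x\Theta=\Omega_0(\lb_*+i0)$, so (\ref{LaxM}) gives $\e\partial_xE=\mathcal UE$ at $\lb_*$. Inserting (\ref{res4}) gives the stated formula.

In case (c) we work with $M^\sharp$, and $\varrho=\bigO(\e^{1/2}\ln^2\e)$. By (\ref{recover}) we have $u=W^\sharp+\bigO(\varrho)$, which is the stated formula.

In case (d) with two contacts of order $4$, both residues appear in (\ref{R1}), and we conclude as in (b). If there is a contact of order $2$, we work with $M^\sharp$. All matching errors are then $\bigO(\e^{1/3})$, so that $u=W^\sharp+\bigO(\e^{1/3})$. This proves Theorem \ref{th3}.

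\begin{thebibliography}{99}
\bibitem{BL} M. Bertola and S.Y. Lee, First colonization of a spectral outpost in random matrix theory, {\em Constr. Approx.} 30 (2009).
\bibitem{BI} P. Bleher and A. Its, Double scaling limit in the random matrix model: the Riemann--Hilbert approach, {\em Comm. Pure Appl. Math.} 56 (2003).
\bibitem{BGG} A. Borodin, V. Gorin and A. Guionnet, Gaussian asymptotics of discrete $\beta$-ensembles, {\em Publ. Math. IH\'ES} 125 (2017).
\bibitem{C} T. Claeys, Birth of a cut in unitary random matrix ensembles, {\em Int. Math. Res. Not.} (2008).
\bibitem{CG1} T. Claeys and T. Grava, Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann--Hilbert approach, {\em Comm. Math. Phys.} 286 (2009).
\bibitem{CG2} T. Claeys and T. Grava, Painlev\'e II asymptotics near the leading edge of the oscillatory zone for the Korteweg--de Vries equation in the small-dispersion limit, {\em Comm. Pure Appl. Math.} 63 (2010).
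\bibitem{CG3} T. Claeys and T. Grava, Solitonic asymptotics for the Korteweg--de Vries equation in the small dispersion limit, {\em SIAM J. Math. Anal.} 42 (2010).
\bibitem{CG4} T. Claeys and T. Grava, The KdV hierarchy: universality and a Painlev\'e transcendent, arXiv:1101.2602.
\bibitem{CG5} T. Claeys and T. Grava, Critical asymptotic behavior for the Korteweg--de Vries equation and in random matrix theory, arXiv:1210.8352.
\bibitem{CK} T. Claeys and A.B.J. Kuijlaars, Universality of the double scaling limit in random matrix models, {\em Comm. Pure Appl. Math.} 59 (2006).
\bibitem{CV1} T. Claeys and M. Vanlessen, The existence of a real pole-free solution of the fourth order analogue of the Painlev\'e I equation, {\em Nonlinearity} 20 (2007).
\bibitem{CV2} T. Claeys and M. Vanlessen, Universality of a double scaling limit near singular edge points in random matrix models, {\em Comm. Math. Phys.} 273 (2007).
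\bibitem{DKM} P. Deift, T. Kriecherbauer and K.T-R McLaughlin, New results on the equilibrium measure for logarithmic potentials in the presence of an external field, {\em J. Approx. Theory} 95 (1998).
\bibitem{DKMVZ} P. Deift, T. Kriecherbauer, K.T-R McLaughlin, S. Venakides and X. Zhou, Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory, {\em Comm. Pure Appl. Math.} 52 (1999).
\bibitem{DVZ} P. Deift, S. Venakides and X. Zhou, New results in small dispersion KdV by an extension of the steepest descent method for Riemann--Hilbert problems, {\em Int. Math. Res. Not.} (1997).
\bibitem{D} B. Dubrovin, On Hamiltonian perturbations of hyperbolic systems of conservation laws, II: universality of critical behaviour, {\em Comm. Math. Phys.} 267 (2006).
\bibitem{FFM} H. Flaschka, M.G. Forest and D.W. McLaughlin, Multiphase averaging and the inverse spectral solution of the Korteweg--de Vries equation, {\em Comm. Pure Appl. Math.} 33 (1980).
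\bibitem{GH} F. Gesztesy and H. Holden, {\em Soliton Equations and Their Algebro-Geometric Solutions, Volume I}, Cambridge University Press, 2003.
\bibitem{G} T. Grava, From the solution of the Tsarev system to the solution of the Whitham equations, {\em Math. Phys. Anal. Geom.} 4 (2001).
\bibitem{GT} T. Grava and F.-R. Tian, The generation, propagation, and extinction of multiphases in the KdV zero-dispersion limit, {\em Comm. Pure Appl. Math.} 55 (2002).
\bibitem{GP} A.V. Gurevich and L.P. Pitaevskii, Nonstationary structure of a collisionless shock wave, {\em Sov. Phys. JETP} 38 (1974).
\bibitem{Ko} S. Kotani, Construction of KdV flow: a unified approach, {\em Peking Math. J.} 6 (2023).
\bibitem{KM} A.B.J. Kuijlaars and K.T-R McLaughlin, Generic behavior of the density of states in random matrix theory and equilibrium problems in the presence of real analytic external fields, {\em Comm. Pure Appl. Math.} 53 (2000).
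\bibitem{LL} P.D. Lax and C.D. Levermore, The small dispersion limit of the Korteweg--de Vries equation I, II, III, {\em Comm. Pure Appl. Math.} 36 (1983).
\bibitem{MM} K.T-R McLaughlin and P.D. Miller, The $\bar\partial$ steepest descent method for orthogonal polynomials on the real line with varying weights, {\em Int. Math. Res. Not.} (2008).
\bibitem{Mo} M.Y. Mo, The Riemann--Hilbert approach to double scaling limit of random matrix eigenvalues near the ``birth of a cut'' transition, {\em Int. Math. Res. Not.} (2008).
\bibitem{O} F.W.J. Olver, {\em Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem{Su} B.I. Suleimanov, Solution of the Korteweg--de Vries equation which arises near the breaking point in problems with a slight dispersion, {\em JETP Lett.} 58 (1993).
\bibitem{V1} S. Venakides, The zero dispersion limit of the Korteweg--de Vries equation with periodic initial data, {\em Trans. Amer. Math. Soc.} 301 (1987).
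\bibitem{V2} S. Venakides, The Korteweg--de Vries equation with small dispersion: higher order Lax--Levermore theory, {\em Comm. Pure Appl. Math.} 43 (1990).
\end{thebibliography}

\end{document}
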